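\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathb{Z}}}
\renewcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\UU}{{\mathrm U}}
\newcommand{\SU}{{\mathrm{SU}}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\Sym}{{\mathrm{Sym}}}
\newcommand{\Cay}{{\mathrm{Cay}}}
\newcommand{\cs}{{\mathrm{cs}}}
\newcommand{\CS}{{\mathrm{CS}}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\gen}[1]{\langle #1\rangle}

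\begin{document}

\title{Chern--Simons invariants and finiteness of ribbon predecessors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed $3$-manifold has only finitely many predecessors under ribbon rational homology cobordism. Nothing is assumed about Betti numbers or geometry, so homology spheres are included. As a consequence, only finitely many knots are ribbon concordant to a given knot.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For closed connected oriented $3$-manifolds, write $Y'\leq Y$ if there is a \emph{ribbon rational homology cobordism} from $Y'$ to $Y$. This means an oriented cobordism $W$, built from $Y'\times[0,1]$ with $1$-handles and $2$-handles, such that $H_*(W,Y';\QQ)=0$. Our main result is the following.

\begin{theorem}\label{main}
For any closed connected oriented $3$-manifold $Y$, there are only finitely many homeomorphism types of manifolds $Y'$ with $Y'\leq Y$.
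\end{theorem}

The corresponding statement for knots was conjectured by Baldwin and Sivek \cite{BS}, as a strengthening of Gordon's question on descending chains \cite[Question 6.2]{Go}. It is a consequence of the theorem.

\begin{cor}\label{knots}
Only finitely many knots in $S^3$ are ribbon concordant to a given knot.
\end{cor}

These are four-dimensional counterparts of Simon's conjecture, proved by Agol and Liu \cite{AL}, that a knot group surjects onto only finitely many knot groups. Here the epimorphism is replaced by a zigzag $\pi_1Y\twoheadrightarrow\pi_1W\hookleftarrow\pi_1Y'$. The middle term is not a $3$-manifold group, and we are given no map from $Y$ to $Y'$.

The relation $\leq$ has been studied a good deal since the work of Daemi, Lidman, Vela-Vick and Wong \cite{DLVW}. Agol showed that ribbon concordance is a partial order \cite{Ag2}, and his argument was adapted to $3$-manifolds in \cite{FMZ,Hu}. Earlier finiteness theorems rely on a fibration. Baldwin, Hanselman and Sivek proved that a knot has finitely many fibered predecessors \cite{BS,BHS}. Agol and Ren proved independently that a fibered knot has finitely many predecessors, none of larger simplicial volume \cite{AR}. Narges and Neda Bagherifard treated integral homology cobordisms to closed fibered manifolds \cite{BB}.

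We now describe the proof. Its outline is that of \cite{AL} and of Liu's work on maps of nonzero degree \cite{Li}: we bound in turn the simplicial volume, the number of pieces, their homeomorphism types, and the gluing maps. The methods have to be different, because we have no map to straighten. Our link between $Y'$ and $Y$ is the theorem of Gerstenhaber and Rothaus \cite{GR}, already used in \cite{Go,DLVW,Ag2}, which extends unitary representations from $Y'$ over $W$. It confines the Chern--Simons invariants of predecessors to a finite set in each dimension (Section \ref{Sec-flat}).

As in Simon's conjecture, the central difficulty is to exclude an infinite family of Dehn fillings $N(s_n)$ of a hyperbolic manifold. We show that such a family has infinitely many Chern--Simons invariants in one fixed dimension. Representations with virtually abelian image do not suffice, since the slopes $s_n$ may converge profinitely to a filling with trivial fundamental group. Instead we bend a permutation representation along many disjoint lifts of immersed surfaces, and prove that the eigenvalues at the cusps can be moved independently (Section \ref{Sec-bend}).

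For the volume we use a congruence. Modulo $p$, the $(p-1)$-st symmetric power of the holonomy is essentially a permutation representation. This allows us to extend it over $W$ with errors of small rank, which the bounded Borel cocycle does not see (Section \ref{Sec-volume}). The JSJ decomposition is treated in Sections \ref{Sec-number}--\ref{Sec-gluing}.

\section{Flat bundles over ribbon cobordisms}\label{Sec-flat}

This section isolates what a predecessor inherits from $Y$, and gives a way to produce many Chern--Simons invariants. If $W$ is a ribbon rational homology cobordism from $Y'$ to $Y$, then $\pi_1Y\to\pi_1W$ is onto, and
\begin{equation}\label{system}
\pi_1W=\gen{\pi_1Y',x_1,\dots,x_k\mid w_1,\dots,w_k},
\end{equation}
where the matrix of exponent sums of the $x_j$ in the $w_i$ is nonsingular. By \cite{GR}, the equations $w_i=1$ have a solution in $\UU(d)$ whenever arbitrary elements of $\UU(d)$ are substituted for their coefficients.

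For a unitary connection over a closed oriented $3$-manifold $M$, let $\cs\in\RR/\ZZ$ be the Cheeger--Simons invariant of the class $c_1^2-2c_2$ \cite{ChS}. It is additive under direct sums. For a connection over a $4$-chain, its value on the boundary is the integral of the Chern--Weil form. Let $\CS_d(M)$ be the set of its values on flat $\UU(d)$-bundles. This set is finite, since $\cs$ is constant on each component of $\Hom(\pi_1M,\UU(d))$.

\begin{lemma}\label{inherit}
Let $Y'\leq Y$, and let $M$ be $Y'$ or a connected summand of $Y'$. Then:
\begin{enumerate}
\item $\CS_d(M)\subset\CS_d(Y)$ for every $d$;
\item $\dim\Hom(\pi_1M,\UU(d))\leq\dim\Hom(\pi_1Y,\UU(d))$ for every $d$;
\item $|\mathrm{Tors}\,H_1(M)|\leq|\mathrm{Tors}\,H_1(Y)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Using the pinch $Y'\to M$, we may assume $M=Y'$. Every representation of $\pi_1Y'$ extends to $\pi_1W$, and a representation of $\pi_1W$ is determined by its restriction to $\pi_1Y$. This gives (1) and (2). The group $H_2(W,Y')$ is free, hence zero, so $H_1(Y')$ injects in $H_1(W)$. The latter is a quotient of $H_1(Y)$ of the same rank. This gives (3).
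\end{proof}

For an oriented slope $r$ on a torus $T$, let $r^*\in H^1(T;\ZZ)$ be its Poincar\'e dual. The characters of $\pi_1T$ which kill $r$ are $\chi_{r,t}=\exp(2\pi i\,t\,r^*)$, for $t\in\RR$. Put
$$\Pi_{r,t}=\chi_{r,t}\oplus\chi_{r,-t}.$$
We write $\Delta$ for the geometric intersection number of slopes. The computation below is of the kind made by Kirk and Klassen \cite{KK}.

\begin{lemma}\label{manyCS}
Given $e\geq1$, $0<\eta\leq1$ and $C$, there is $b_0$ with the following property. Let $T\times[0,1]\subset M$ be a thickened torus, and let $r,r'$ be slopes on $T$ with $\Delta(r,r')\geq b_0$. Suppose $M-T\times(0,1)$ carries a smooth family of flat $\UU(d)$-bundles $\rho_{t,t'}$, for $|t|,|t'|\leq\eta$, whose restrictions to $T\times0$ and $T\times1$ are smoothly identified with
$$(A\otimes\Pi_{r,t})\oplus B\quad\text{and}\quad(A\otimes\Pi_{r',t'})\oplus B.$$
Here $A$ and $B$ are fixed unitary representations of $\pi_1T$, and $\dim A=e$. Then $|\CS_d(M)|>C$.
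\end{lemma}

\begin{proof}
Let $b=\Delta(r,r')$. The characters killing both $r$ and $r'$ are $\chi_{r,k/b}=\chi_{r',uk/b}$, where $k\in\ZZ/b$ and $u$ is a fixed unit. By the pigeonhole principle, at least $\eta^2b/4$ values of $k$ admit $t\equiv k/b$ and $t'\equiv uk/b$ modulo $1$ with $|t|,|t'|\leq\eta$. For such $k$, the bundle $\rho_{t,t'}$ glues up to a flat bundle $\rho_k$ over $M$.

The path $\rho_{\tau t,\tau t'}$, $\tau\in[0,1]$, defines a connection on $(M-T\times(0,1))\times[0,1]$ whose Chern--Weil $4$-form vanishes. Hence $\cs(\rho_k)-\cs(\rho_0)$ is, up to sign, the invariant of the resulting connection on $T\times\partial[0,1]^2$. That connection is a sum of line bundles, each pulled back from the Poincar\'e bundle along a loop in $H^1(T;\RR/\ZZ)$. The loops coming from $B$ are constant. Each character in $A$ gives two loops, which together bound a parallelogram with sides $t\,r^*$ and $t'r'^*$. The integral of $c_1^2$ over $T$ times this parallelogram is $\pm2btt'$. Therefore
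$$\cs(\rho_k)-\cs(\rho_0)=\pm2euk^2/b\pmod\ZZ .$$

If there are at most $C$ values, this function is constant on a subset of $\ZZ/b$ of density at least $\eta^2/4C$. Applying the pigeonhole principle twice to the gaps in this subset, we find in it elements $k,k+i,k+j,k+i+j$, with $i,j>0$ bounded in terms of $\eta$ and $C$. Taking the second difference, $b$ divides $4eij$. So $b$ is bounded.
\end{proof}

\section{Representations with prescribed holonomy}\label{Sec-bend}

A representation of $\ZZ^2$ is \emph{$m$-regular} if it is a multiple of the regular representation of $(\ZZ/m)^2$. A unitary representation of a $3$-manifold group is \emph{$m$-regular} if it is so on every boundary torus. Such representations of equal dimension can be glued along any homeomorphisms of tori. ``Sufficiently divisible'' means divisible by some fixed positive integer. The goal of this section is the following theorem.

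\begin{theorem}\label{bend}
Let $N$ be a compact orientable $3$-manifold whose interior is hyperbolic of finite volume, and let $T_1,\dots,T_c$ be some of its boundary tori. Let $r_i,u_i$ be a basis of $\pi_1T_i$, where the slopes $r_i$ are sufficiently long. For every sufficiently divisible $m$, there are $d$ and a smooth family of nonabelian representations $\rho_\theta:\pi_1N\to\UU(d)$ such that:
\begin{enumerate}
\item $\theta$ ranges over a nonempty open subset of an affine space $\{(\theta_{ij})\in\RR^{c\times d}:\sum_j\theta_{ij}=n_i\}$, where $n_i\in\ZZ$;
\item $\rho_\theta(r_i)=1$, and $\rho_\theta(u_i)$ has the $d$ distinct eigenvalues $\exp(2\pi\sqrt{-1}\,\theta_{ij})$;
\item $\rho_\theta$ is $m$-regular on the other boundary tori.
\end{enumerate}
\end{theorem}

Let $X$ be the filling of $N$ along the $r_i$, let $\Gamma=\pi_1X$, and let $\gamma_i$ be the cores. By \cite{Th}, $X$ is hyperbolic and the $\gamma_i$ are disjoint simple geodesics. So the subgroups $\gen{\gamma_i}$ form a malnormal family.

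\subsection{Thin surfaces}

Call a subgroup of $\Gamma$ \emph{admissible} if it is convex cocompact and meets every conjugate of every $\gen{\gamma_j}$ trivially. We assemble surfaces from small admissible pieces, in the spirit of Cooper and Futer \cite{CF}.

\begin{lemma}\label{small}
If the $r_i$ are sufficiently long, all but countably many points of $\partial\HH^3$ lie in arbitrarily small open Jordan disks bounded by limit sets of admissible subgroups.
\end{lemma}

\begin{proof}
By \cite{CF}, any two planes at positive distance in $\HH^3$ are separated by a lift of a closed quasi-Fuchsian surface of $N$. For a unit vector $v$, let $C_t(v)$ be the boundary of the plane orthogonal to the geodesic of $v$ at time $t$. Take a ball in $\HH^3$ whose image contains a neighborhood of the thick part of $N$. By compactness, there are finitely many quasi-Fuchsian subgroups such that, for every $v$ based in this ball, one of their limit sets separates $C_0(v)$ from $C_1(v)$, at a definite distance from both.

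Long fillings converge to $N$ algebraically and geometrically, and quasi-Fuchsian groups are structurally stable. So the same property holds for the images of these subgroups in $\Gamma$. Their convex cores stay in a bounded part of $X$, while the $\gamma_j$ go to infinity. So they are admissible.

If $\xi$ is fixed by no parabolic and by no conjugate of a $\gamma_j$, a ray to $\xi$ enters translates of the ball at arbitrarily large times. This gives the disks around $\xi$.
\end{proof}

The next lemma is the usual combination argument, cf.\ \cite{Gi}.

\begin{lemma}\label{combine}
Let $Q,R$ be admissible, with limit sets in an open set $U$. There is an admissible subgroup, with limit set in $U$, containing finite-index subgroups of $Q$ and $R$.
\end{lemma}

\begin{proof}
Fix $o\in\HH^3$. The group $I=Q\cap R$ is finitely generated, hence separable \cite{Ag1}. Given $L$, choose a finite-index subgroup $\Gamma'\supset I$ such that every element of $\Gamma'-I$ moves $o$ by more than $L$. Let $H=\gen{Q\cap\Gamma',R\cap\Gamma'}$.

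Write $h\in H-I$ as an alternating product of elements of $(Q\cap\Gamma')-I$ and $(R\cap\Gamma')-I$, with least total displacement of $o$. A point near both $Qo$ and $Ro$ is near $Io$. By minimality, the Gromov products at the corners of the corresponding broken geodesic are therefore bounded independently of $L$. So for large $L$, the geodesic $[o,ho]$ is a concatenation of segments of length at least $L-C$, each within distance $C$ of a translate of $Qo$ or $Ro$, where $C$ is independent of $L$. The first segment is near $Qo$ or $Ro$ itself.

It follows that $H$ is convex cocompact, with limit set in $U$ for large $L$. Since $Q$ and $R$ are admissible, a lift of $\gamma_j$ stays within distance $C$ of $Qo$ or $Ro$ only for a bounded time. Hence $H$ is admissible for large $L$.
\end{proof}

Normalize $\gamma_i$ as $z\mapsto\lambda z$ with $|\lambda|>1$. Choose a circle $|z|=t$ missing the exceptional points of Lemma \ref{small}. Cover it by finitely many Jordan disks from that lemma, with closures in the annulus $t|\lambda|^{-1/3}<|z|<t|\lambda|^{1/3}$. The union of their boundaries separates $0$ from $\infty$. Lemma \ref{combine} gives an admissible group $H_i$ whose limit set lies in the annulus and separates $0$ from $\infty$.

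Take a small neighborhood of the convex hull of this limit set. Let $\tilde\Sigma_i$ be its boundary component facing $0$, and let $L_i$ be the stabilizer of $\tilde\Sigma_i$ in $H_i$. It acts cocompactly. After an equivariant perturbation, $\tilde\Sigma_i$ is smooth and transverse to all lifts of the cores. By convexity,
\begin{equation}\label{thin}
\tilde\Sigma_i\text{ meets the axis of }\gamma_i\text{ once, and }\gamma_i^p\tilde\Sigma_i\cap\tilde\Sigma_i=\emptyset\text{ for }p\neq0.
\end{equation}
By Lemma \ref{combine} again, one admissible group $H$ contains a finite-index subgroup of every $L_i$.

\subsection{A cover with many disjoint walls}

We use the following facts about group-theoretic Dehn fillings $G\to\bar G$ of a group which is hyperbolic relative to $\mathcal P$. Each holds for all sufficiently long fillings of the indicated kind.

\begin{itemize}
\item[(F1)] The quotients of the peripheral groups embed in $\bar G$, which is hyperbolic relative to them, and any given finite subset of $G$ embeds \cite{Os}. If $\mathcal P$ is a malnormal family, so is its image \cite[Section 2]{GM}.
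\item[(F2)] If $G$ is virtually compact special, and the kernels are sufficiently deep subgroups of finite index, then $\bar G$ is hyperbolic and virtually compact special \cite{Wi,Ei}. This applies to $\Gamma$ by \cite{Ag1,Wi}.
\item[(F3)] Let $H$ be relatively quasiconvex. Suppose that $H$ contains the kernel of each maximal parabolic subgroup which it meets in an infinite group. Then the image of $H$ is relatively quasiconvex, and its peripheral structure is the image of that of $H$ \cite[Section 4]{AGM}, \cite[Section 4]{GM}.
\item[(F4)] Let $G$ be hyperbolic and $H$ infinite and quasiconvex. There is a peripheral structure $\mathcal P_H$, consisting of conjugates of groups commensurable with subgroups of $H$, whose fillings with sufficiently deep kernels of finite index satisfy the hypothesis of (F3) and lower the height of $H$ \cite[Appendix]{Ag1}. The height is a nonnegative integer which vanishes exactly for finite subgroups.
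\end{itemize}

\begin{lemma}\label{quotient}
Let $\Gamma_1\lhd\Gamma$ have finite index, and let $m$ be sufficiently divisible. There is a hyperbolic virtually compact special quotient $\bar\Gamma=\Gamma/K$, with $K\subset\Gamma_1$, in which $H$ has finite image and the $\gen{\gamma_i}$ embed as a malnormal family. Moreover, $K$ meets each cusp group in $m\ZZ^2$.
\end{lemma}

\begin{proof}
This is the induction of \cite[Appendix]{Ag1}, with the $\gen{\gamma_i}$ kept as additional peripheral groups with trivial kernels. First fill the cusps along $m\ZZ^2$. Then fill along $\mathcal P_H$ repeatedly until $H$ is finite. Take all kernels inside the image of $\Gamma_1$, and deep enough for the groups $(\ZZ/m)^2$ to embed.

By (F1) and (F2), each quotient is hyperbolic and virtually compact special, and the $\gen{\gamma_i}$ remain an almost malnormal family. Being torsion-free, they remain malnormal. By (F3), the image of $H$ remains quasiconvex and meets their conjugates trivially. Hence the union of $\mathcal P_H$ with the $\gen{\gamma_i}$ is a peripheral structure at the next step.
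\end{proof}

The elements $g\notin L_i$ with $g\tilde\Sigma_i\cap\tilde\Sigma_i\neq\emptyset$ form finitely many double cosets of $L_i$. By \eqref{thin}, they lie outside $L_i\gen{\gamma_i}L_i$. The elements $g\notin L_i\gen{\gamma_i}$ which carry the axis of $\gamma_i$ to a line meeting $\tilde\Sigma_i$ form finitely many double cosets $L_ig\gen{\gamma_i}$. Products of finitely generated subgroups of $\Gamma$ are separable \cite[Theorem 2.2]{MM}. So we can choose $\Gamma_1$ such that these two kinds of elements lie outside $L_i\gen{\gamma_i}L_i\Gamma_1$ and $L_i\gen{\gamma_i}\Gamma_1$, respectively.

Apply Lemma \ref{quotient}. The closed surface $\Sigma_i=\tilde\Sigma_i/(L_i\cap K)$ is immersed in $X$ and cooriented. Let $z_i\in\Sigma_i$ be the image of the crossing point in \eqref{thin}.

In a regular cover of $X$ between $\HH^3/K$ and $X$, a \emph{wall of type $i$} is a lift $w$ of the immersion of $\Sigma_i$. Different lifts count as different walls even if they have the same image. A \emph{strand} is a component of the preimage of some $\gamma_j$. The strand through $w(z_i)$ is the \emph{home} of $w$. We write $w+p$ for the image of $w$ under the deck transformation which translates its home by $p$ turns of $\gamma_i$.

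\begin{lemma}\label{walls}
There are an integer $p_0>0$ and a finite regular cover $\hat X\to X$ with nonabelian deck group, in which the cusps correspond to $m\ZZ^2$ and all strands have the same degree $\ell>p_0$, such that:
\begin{enumerate}
\item each wall is embedded and meets its home exactly once;
\item for $0<p<\ell$, the walls $w$ and $w+p$ are disjoint, and the points $w(z)$ and $(w+p)(z)$ lie on a common strand only if $z=z_i$;
\item the only strand meeting both $w$ and $w+p_0$ is their home;
\item there is a set $\mathcal W$ of pairwise disjoint walls such that, for each strand $a$ and each $0<p<\ell$, some $w$ with home $a$ has $w,w+p\in\mathcal W$.
\end{enumerate}
\end{lemma}

\begin{proof}
First consider $\HH^3/K$. If $k\in K$ and $k\gamma_i^p\tilde\Sigma_i$ meets $\tilde\Sigma_i$, then $k\gamma_i^p\in L_i$ by the choice of $\Gamma_1$. Since $L_i$ has finite image in $\bar\Gamma$, we get $p=0$ and $k\in L_i$. Similarly, if $k$ carries the axis of $\gamma_i$ to a line meeting $\tilde\Sigma_i$, then $k\in L_i$. This proves (1), and the disjointness in (2) for all $p\neq0$. By malnormality, a nontrivial translation of the home preserves no other strand. This proves the rest of (2). It also proves (3) for all large $p_0$, since a wall meets finitely many strands. Each wall meets at most $D$ other walls, for some $D$. The same bound holds in every intermediate regular cover.

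Apart from the last assertion of (2), properties (1)--(3) say that finitely many elements of $\bar\Gamma$ are nontrivial or lie outside some $\gen{\gamma_j}$. Quasiconvex subgroups of $\bar\Gamma$ are separable, so these properties persist in all sufficiently deep finite quotients. The remaining assertion says that $\gen{\gamma_i}$ meets finitely many given conjugates of the $\gen{\gamma_j}$ trivially. For sufficiently divisible $\ell$, fill $\bar\Gamma$ along the $\gamma_j^\ell$. By (F1) and (F2), the result is residually finite and contains the groups $\gen{\gamma_j}\cong\ZZ/\ell$ as a malnormal family. A sufficiently deep finite quotient of it satisfies (1)--(3). Note that $D$ is independent of $\ell$.

For (4), toss a fair coin for each wall. Put $w$ in $\mathcal W$ if it shows heads and all other walls meeting it show tails. Fix $a$ and $p$. For each of the $\ell$ walls $w$ with home $a$, the event $w,w+p\in\mathcal W$ involves at most $2D+2$ coins, and by (2) it has probability at least $4^{-D-1}$. At least $\ell/(2D+2)^2$ of these events involve disjoint sets of coins. So the requirement for $(a,p)$ fails with probability exponentially small in $\ell$. It shares coins with at most $(D+1)^2\ell^2$ other requirements. For large $\ell$, the Lov\'asz local lemma provides $\mathcal W$.
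\end{proof}

\subsection{Bending}

We use a form of bending, cf.\ \cite{JM}, which mixes the sheets of a cover. Let $\hat X$ have $S$ strands. Take $\nu$ disjoint copies of $(\hat X,\mathcal W)$, where $\nu>4S$ is even. They form a cover of $X$ of some degree $d$, and hence define a flat bundle over $X$ whose fibers have the sheets as basis.

Suppose the copies of $\mathcal W$ contain $k_i$ walls of type $i$, and let $A=(A_i)\in\prod_i\SU(k_i)$. Modify parallel transport as follows. When a path crosses $\Sigma_i$ at $z$, apply $A_i^{\pm1}$ to the $k_i$ basis vectors $w(z)$, according to the coorientation. The walls are embedded and disjoint, so operations at different points $z$ with the same image in $X$ involve disjoint sets of basis vectors. They commute, and the new transport is flat. Call its holonomy $\rho_A$. It is $m$-regular at the cusps, and it is nonabelian for $A$ near $1$. Also $\det\rho_A(\gamma_i)=1$, because $\nu$ is even.

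Let $A^0$ be a generic diagonal element near $1$. Then $\rho_{A^0}(\gamma_i)$ has one block for each strand $a$ over $\gamma_i$, with characteristic polynomial $x^\ell-\alpha_a$. By Lemma \ref{walls}, if $a\neq a'$ then some selected wall meets $a$ once and misses $a'$. So the $\alpha_a$ are distinct, and all eigenvalues are simple. Near $A^0$, the list $\Theta(A)$ of their logarithms is an analytic function of $A$. We complexify it.

A covector $c$ assigns a number to each eigenvalue. Call it \emph{trivial} if for each $i$ it is constant on the eigenvalues of $\gamma_i$. Trivial covectors annihilate $d\Theta$. It suffices to show that no others do at a generic point. Indeed, this then holds at unitary points arbitrarily near $A^0$, and a local section of $\Theta$ proves Theorem \ref{bend}.

\medskip\noindent\textbf{First derivatives.}
Let $E$ be the matrix unit from $w$ to $w+p$, where both walls are selected and have home $a$. Replace $A^0$ by $A^0(1+sE)$. To first order, only the diagonal blocks of the variation affect simple eigenvalues. By Lemma \ref{walls}(2), the only contribution is a shortcut in the block of $a$, which creates a cycle of length $\ell-p$. The polynomial of this block becomes $x^\ell-\alpha_a-s\kappa x^p$, where $\kappa\neq0$. So $d\Theta(E)$ is a nonzero multiple of the vector $(\lambda^p)_{\lambda^\ell=\alpha_a}$. We have all $0<p<\ell$ at our disposal. Therefore a covector annihilating $d\Theta$ at $A^0$ has a single value $c_a$ on each strand $a$.

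\medskip\noindent\textbf{Second derivatives.}
Let $c$ be such a covector. Let $\mathfrak z$ be the span of the matrix units joining walls in different copies of $\hat X$, and let $Q_c$ be the Hessian of $c\circ\Theta$ on $\mathfrak z$. Conjugation by a scalar on each copy fixes $A^0$ and preserves $\Theta$. Hence $d\Theta$ vanishes on $\mathfrak z$ at $A^0$, and $Q_c$ is an orthogonal sum of forms $Q_c^{\mu\mu'}$, one for each pair of copies.

Let $a,a'$ be strands over the same $\gamma_i$, in copies $\mu\neq\mu'$. Choose selected walls $w,w+p_0$ with home $a$, and $w',w'+p_0$ with home $a'$. Let $E$ be the matrix unit from $w$ to $w'$, and $E'$ the one from $w'+p_0$ to $w+p_0$. Consider $A^0(1+sE+tE')$. By Lemma \ref{walls}(1) and (3), exactly one cycle uses one jump of each kind, and it has length $\ell$. So to second order, the only change in the characteristic polynomials is that $(x^\ell-\alpha_a)(x^\ell-\alpha_{a'})$ becomes
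$$(x^\ell-\alpha_a)(x^\ell-\alpha_{a'})-st\kappa x^\ell,\qquad\kappa\neq0.$$
It follows that $Q_c(E,E')=\kappa(c_a-c_{a'})/(\alpha_a-\alpha_{a'})$. Thus $Q_c^{\mu\mu'}=0$ only if $c$ agrees with a single trivial covector on both copies.

Suppose $c$ is nontrivial. Subtract a trivial covector so that $c$ is supported on as few copies as possible, say $\sigma\geq1$. For each of these copies $\mu$, at least $\nu/2$ of the forms $Q_c^{\mu\mu'}$ are nonzero. Hence $\rk Q_c\geq\sigma\nu/4>\sigma S$. On the other hand, these covectors lie in finitely many linear spaces of dimension $\sigma S$. So the union of the kernels of all $Q_c$, for $c$ nontrivial, has smaller dimension than $\mathfrak z$. Choose $E\in\mathfrak z$ outside it.

Suppose $d\Theta$ were annihilated at $A^0\exp(tE)$, for a sequence $t\to0$, by unit covectors $c_t$ in a fixed complement of the trivial ones. A limit $c$ annihilates $d\Theta$ at $A^0$. Evaluating on $\mathfrak z$ and dividing by $t$ gives $Q_c(E,\cdot)=0$, a contradiction. Theorem \ref{bend} is proved.

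\section{A bound on the simplicial volume}\label{Sec-volume}

\begin{prop}\label{volume}
If $M$ is a prime summand of $Y'\leq Y$, then $\|M\|\leq\|Y\|$.
\end{prop}

Recall that $v_3\|M\|$ is the total volume of the hyperbolic pieces of $M$, where $v_3$ is the volume of the regular ideal tetrahedron. We may assume that there is such a piece, possibly $M$ itself. As in the fibered case \cite{AR}, the plan is to extend a bounded cohomology class over $W$.

A Heegaard splitting gives a presentation $\pi_1M=\gen{a_1,\dots,a_g\mid r_1,\dots,r_g}$. The surface relation gives an identity
\begin{equation}\label{identity}
[r_1,t_1]\cdots[r_g,t_g]=1
\end{equation}
in the free group $\Phi$ on the $a_j$, where the $t_j$ come from a basis for the group of the second handlebody. After stabilizing and sliding handles, we may assume that $t_1,t_2$ represent elements of the group of one hyperbolic piece, with $t_1^it_2^j\neq1$ for $(i,j)\neq(0,0)$.

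\subsection{A congruence}

The holonomies of the hyperbolic pieces lift to $\mathrm{SL}_2$ of a number field. Let $p\to\infty$ through primes which split completely in it, and put $N=p+1$. The holonomies then lie in $\mathrm{SL}_2(\ZZ_p)$. We fix an embedding $\QQ_p\subset\CC$ extending that of the number field.

\begin{lemma}\label{congruence}
There are homomorphisms $\sigma:\Phi\to S_N$ and $\tau:\Phi\to\GL_N(\ZZ_p)$, congruent modulo $p$, with the following properties.
\begin{enumerate}
\item The matrices $\sigma(r_j)-1$ and $\tau(r_j)-1$ have rank $o(N)$.
\item On words representing elements of a hyperbolic piece, $\tau$ agrees up to rank $o(N)$ with a conjugate of $1\oplus\Sym^{p-1}$ of the holonomy. If the element is nontrivial, its image under $\sigma$ has $o(N)$ fixed points.
\item The cellular cochain complex of $M$, with coefficients in $M_N(\FF_p)$ under conjugation by $\sigma$, is exact up to subspaces of dimension $o(N^2)$.
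\end{enumerate}
\end{lemma}

\begin{proof}
Let each hyperbolic piece act on $\mathbb P^1(\FF_p)$. The functions on this set are the direct sum of the constants and the homogeneous polynomials of degree $p-1$. So this permutation representation is congruent to a conjugate of $1\oplus\Sym^{p-1}$, which we take as its lift to $\ZZ_p$. A nontrivial element has at most two fixed points for large $p$. By residual finiteness, each Seifert fibered piece also acts on $N$ points so that nontrivial elements have $o(N)$ fixed points. In this case take the permutation matrices as the lift.

Consider a JSJ torus, with group $\gen{x,y}$. By Rokhlin's lemma, the sets on both sides can be tiled, up to $o(N)$ points, by equally many squares $\{x^iy^j\omega:0\leq i,j<L\}$, where $L\to\infty$ slowly. Choose a bijection which matches the squares. On each side, replace the basis vector $e_{x^iy^j\omega}$ by the image of $e_\omega$ under the lift of $x^iy^j$. The new bases are congruent to the old ones. So the matrix matching them is congruent to the bijection, and it intertwines the lifts of $x$ and $y$ up to rank $o(N)$. Express each $a_j$ as a path in the graph of groups, and evaluate. This defines $\sigma$ and $\tau$ satisfying (1) and (2).

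For (3), work with sequences of vector spaces modulo those of dimension $o(N^2)$. In this abelian category the coefficients form a module over $\pi_1M$. By Mayer--Vietoris, it suffices to treat the pieces and the tori. There the cohomology is that of covers of degree $N^2$, in which nontrivial elements have $o(N^2)$ fixed points. The $L^2$-Betti numbers vanish, so the rational Betti numbers of these covers are $o(N^2)$ by the approximation theorem \cite{Lu,ES}. By Hadamard's inequality, the ranks of their boundary matrices drop by $O(N^2/\log p)$ on reduction modulo $p$.
\end{proof}

\subsection{An irreducible family}

We shall join $\sigma$ to $\tau$ within one irreducible variety. The obstructions will be absorbed by errors of small rank, by means of the following lemma.

\begin{lemma}\label{absorb}
Let $\mathcal M\subset M_N(\FF_p)^g$ be a subspace of dimension at most $\epsilon N^2$, where $\epsilon<1/4$. There is a matrix $\bar P$, with at most $2\sqrt\epsilon N+1$ columns, such that no nonzero $(F_j)\in\mathcal M$ satisfies $F_j\bar P=0$ and $\bar P^TF_j=0$ for all $j$.
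\end{lemma}

\begin{proof}
A vector $v$ defines a linear map $\mathrm{ev}_v:(F_j)\mapsto(F_jv)$ on $\mathcal M$. As long as one of these has rank at least $\sqrt\epsilon N$, make $v$ a column and replace $\mathcal M$ by the kernel. This stops within $\sqrt\epsilon N$ steps. Then add a column $v_0$ for which $\mathrm{ev}_{v_0}$ has maximal rank, and let $I$ be its image. Every $\mathrm{ev}_v$ sends $\ker\mathrm{ev}_{v_0}$ into $I$. Otherwise some $\mathrm{ev}_{v_0+tv}$ would have larger rank, since $p>\dim I+1$. Finally add $\dim I$ columns whose transposes detect all nonzero elements of $I$.
\end{proof}

\begin{lemma}\label{family}
Let $\delta>0$. For large $p$, the point $\tau$ lies in an irreducible subvariety $V\subset\GL_N(\CC)^g$ in which the unitary points are Zariski dense, and on which $\rk(r_j-1)\leq\delta N$ for all $j$.
\end{lemma}

\begin{proof}
The main issue is that \eqref{identity} makes the equations $r_j=1$ redundant. We introduce variables which remove the redundancy, and then use \eqref{identity} to show that they have small rank. Below, $C$ denotes constants depending only on $g$.

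\medskip\noindent\textbf{Step 1. Coordinates.}
We regard words as matrix functions of $a\in\GL_N^g$, and work over $\ZZ_{(p)}$ on an \'etale neighborhood of $\sigma$. So a matrix function equal to $1$ at $\sigma$ may be assumed to have an inverse and a square root. Put $f^\dagger(a)=f(a^{-T})^T$, and take the neighborhood invariant under $a\mapsto a^{-T}$. Words satisfy $f^\dagger=f^{-1}$.

Let $\Cay(X)=(1+X)(1-X)^{-1}$, so that
\begin{equation}\label{cayley}
\Cay(X)\Cay(X')-1=2(1-X)^{-1}(X+X')(1-X')^{-1}.
\end{equation}
Define functions $X_j,H_j,W_j$, which vanish at $\sigma$ and change sign under $\dagger$, by
$$r_j=\sigma(r_j)\Cay(X_j),\qquad H_j=X_j-t_jX_jt_j^{-1},\qquad\Cay(W_j)=[\Cay(X_j),t_j].$$
By \eqref{cayley}, $W_j=FH_jF'$, where $F=F'=1$ at $\sigma$. The function $G=F'(F^\dagger)^{-1}$ satisfies $H_jG=G^\dagger H_j$. So does its square root, by the binomial series. Therefore
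$$W_j=T_jH_jT_j^\dagger,\qquad T_j=F(G^{1/2})^\dagger.$$
Put $T=T_1^{-1}T_2$. By \eqref{identity}, \eqref{cayley} and Lemma \ref{congruence}(1),
\begin{equation}\label{bianchi}
\rk(H_1+TH_2T^\dagger)\leq2\sum_{j\geq3}\rk X_j+o(N).
\end{equation}

\medskip\noindent\textbf{Step 2. Equations.}
Choose $\theta>0$ small, then an integer $\kappa$ large, and then an integer $L$ large, so that $\epsilon=(1-\theta)^\kappa+1/L$ satisfies $\kappa^2\sqrt\epsilon\leq\theta$. Tile all but $o(N)$ of the $N$ points by segments $\{t_2^j\omega:0\leq j<L\}$, and select each segment with probability $\theta$. Let $\Omega_0$ be the union of the selected segments. For $1\leq i\leq\kappa$, let $\Omega_i$ be the set of points in $t_1^i\Omega_0$ and in no earlier set. Put $\Omega_+=\Omega_1\cup\dots\cup\Omega_\kappa$.

For all but $o(N)$ points $\omega$, the points $t_1^{-i}\omega$, $0\leq i\leq\kappa$, lie in different segments. So for some selection, $|\Omega_0|\leq3\theta N$, and at most $3\epsilon N$ points lie outside $\Omega_0\cup\Omega_+$. Let $\pi_i$ and $\pi_+$ be the coordinate projections to $\Omega_i$ and $\Omega_+$.

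Let $B_0$ be the $N\times|\Omega_0|$ matrix function with columns $t_2^je_\omega$, where $\omega$ is the initial point of a selected segment and $0\leq j<L$. Let $B$ be the square matrix function whose column at $t_1^i\omega'\in\Omega_i$ is $t_1^iTB_0e_{\omega'}$, for $0\leq i\leq\kappa$, and whose other columns are standard. Then $B=1$ at $\sigma$. For a matrix $Z=\pi_+Z\pi_+$, put
$$S(Z)=-\sum_{i=1}^\kappa\sum_{l=1}^it_1^{-l}B(\pi_iZ+Z\pi_i)B^\dagger t_1^l.$$
Telescoping gives
\begin{equation}\label{telescope}
S(Z)-t_1S(Z)t_1^{-1}=2BZB^\dagger+TB_0(\cdots)+(\cdots)(TB_0)^\dagger.
\end{equation}

Let $\mathcal X$ be the scheme defined by the $gN^2$ equations
$$X_1=S(Z)+\Lambda_1,\qquad X_2=B_0U-U'B_0^\dagger+\Lambda_2,\qquad X_j=\Lambda_j\quad(j\geq3),$$
where $\Lambda_j=PQ_j-Q_j'P'$. The unknowns are $a$ and the matrices $Z,U,U',P,P',Q_j,Q_j'$. Here $P,Q_j'$ have size $N\times e$ and $P',Q_j$ have size $e\times N$. The number $e\leq C\sqrt\epsilon N$ will be chosen in Step 4.

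\medskip\noindent\textbf{Step 3. Ranks.}
The matrix $J=\pi_+B^{-1}$ satisfies $JTB_0=0$. Also $\rk(JTt_2B_0)\leq N/L$, as only the ends of the segments contribute. Multiply the matrix in \eqref{bianchi} by $J$ on the left and by $J^\dagger$ on the right, and use \eqref{telescope}. We find that on $\mathcal X$,
$$\rk Z\leq C(e+N/L)+o(N).$$
Since $\rk S(Z)\leq2\kappa^2\rk Z$, every $X_j$ has rank at most $C\theta N$. So $\rk(r_j-1)\leq\delta N$ on $\mathcal X$, if $\theta$ is small enough.

\medskip\noindent\textbf{Step 4. Smoothness.}
Linearize the equations modulo $p$ at $a=\sigma$, with $Z,U,U',Q_j,Q_j'$ zero. We neglect dimensions $o(N^2)$. Varying $a$ gives the $2$-coboundaries. By Lemma \ref{congruence}(3), these form the kernel of the next coboundary map
$$(X_j)\longmapsto\sum_j(X_j-t_jX_jt_j^{-1})\in M_N(\FF_p).$$
Under this map, the variations of $U$ inject into the matrices with rows supported in $\Omega_0\cup t_2\Omega_0$, with codimension at most $N^2/L$. The same holds for $U'$ and columns. Modulo such rows and columns, the variations of $Z$ give all matrices supported on $\Omega_+\times\Omega_+$, by \eqref{telescope}. So the derivative in $a,Z,U,U'$ has cokernel of dimension at most $C\epsilon N^2$.

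Apply Lemma \ref{absorb} to the annihilator of its image under the trace pairing. We obtain $\bar P$ such that the full derivative is onto when $P=\bar P$ and $P'=\bar P^T$. The matrices $X_j(\tau)$ are divisible by $p$ and have rank $o(N)$. Add to $\bar P$ the reduction of a basis of the saturation of the sum of their images. This determines $e$, and an $\FF_p$-point $\bar x$ at which $\mathcal X$ is smooth over $\ZZ_{(p)}$.

Two lifts of $\bar x$ concern us. The first, $x_\sigma$, has $a=\sigma$, $P$ an integer lift of $\bar P$, $P'=P^T$, and all other unknowns zero. The second, $x_\tau$, is defined over $\ZZ_p$. It has $a=\tau$, it has $PQ_j=X_j(\tau)$ with $Q_j$ divisible by $p$, and it has $Z,U,U',Q_j'$ zero. The local ring of $\mathcal X_{\ZZ_p}$ at $\bar x$ is regular, hence a domain. So both lifts lie on one irreducible component of $\mathcal X_{\QQ_p}$. This component has a smooth rational point, so it remains irreducible over $\CC$.

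The equations are preserved by the antiholomorphic involution
$$a\mapsto(a^*)^{-1},\quad Z\mapsto-Z^*,\quad U\leftrightarrow U'^*,\quad P\leftrightarrow P'^*,\quad Q_j\leftrightarrow Q_j'^*.$$
It fixes the smooth point $x_\sigma$. Nearby, its fixed set is totally real of full dimension, and so it is Zariski dense in the component. At fixed points, $a$ is unitary. Let $V$ be the closure of the projection of this component.
\end{proof}

\subsection{The Borel cocycle}

Bucher, Burger and Iozzi \cite{BBI}, following Goncharov, define a $\GL_N(\CC)$-invariant cocycle $\mathcal B$ on all quadruples of complete flags. It is a sum over $j_0,\dots,j_3\in\{0,\dots,N-1\}$. A term vanishes unless the space $\sum_iF_i^{j_i+1}/\sum_iF_i^{j_i}$ has dimension $2$ and each $F_i^{j_i+1}$ projects to a line in it. In that case the term is the signed volume of the ideal tetrahedron spanned by the four lines.

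Put $c_N=(N^3-N)/6$. They prove that $|\mathcal B|\leq c_Nv_3$, and that on the Veronese flags of $\Sym^{N-1}$ the cocycle is $c_N$ times the volume cocycle. Adding a trivial summand as the last step of these flags does not change its value.

\begin{lemma}\label{lipschitz}
If $\rk(y-1)\leq e$, replacing one flag $F$ by $yF$ changes $\mathcal B$ by at most $6eN^2v_3$.
\end{lemma}

\begin{proof}
Suppose $F_2$ and $F_3$ differ only in dimension $k$. A nonzero term of $\mathcal B(F_0,\dots,F_3)$ must have $j_2=j_3=k-1$, since otherwise the last two lines vanish or coincide. For each $j_0$ at most one $j_1$ contributes, since these two lines are dependent for all larger $j_1$. So $|\mathcal B|\leq Nv_3$ in this case. By the cocycle identity, changing a flag in one dimension changes $\mathcal B$ by at most $3Nv_3$.

Now $\dim(F^j\cap yF^j)\geq j-e$ for all $j$. So the permutation $\pi$ giving the relative position of $F$ and $yF$ has $\sum_j|\pi(j)-j|\leq2eN$. This sum bounds the number of inversions of $\pi$. Hence $2eN$ such changes lead from $F$ to $yF$.
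\end{proof}

\begin{proof}[Proof of Proposition \ref{volume}]
Let $\beta_N(g_0,\dots,g_3)$ be the average of $\mathcal B(g_0F_0,\dots,g_3F_3)/c_N$ over four independent flags, for the $\UU(N)$-invariant measure. It is a continuous homogeneous cocycle on $\GL_N(\CC)$, bounded by $v_3$.

Project the coefficients of \eqref{system} to $\pi_1M$, and let $G$ be the resulting quotient of $\pi_1W$. Lift the coefficients to $\Phi$. The set of $a$ for which the equations $w_i=1$ have a solution in $\GL_N(\CC)$ is constructible, and it contains all unitary $a$. So it contains a nonempty Zariski open subset of the variety $V$ of Lemma \ref{family}, and hence points of $V$ arbitrarily near $\tau$.

Let $\delta\to0$ slowly as $p\to\infty$. For each $p$, choose such a point, so near $\tau$ that $\beta_N$ changes by less than $1/p$ on words of length at most $p$, and choose a solution. Pull $\beta_N$ back to the free group on the $a_j$ and the $x_i$, and take an ultralimit. Each relator of $G$ is satisfied up to rank $o(N)$. By Lemma \ref{lipschitz}, the limit descends to a cocycle $\beta$ on $G$, with $|\beta|\leq v_3$.

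Replacing the average over flags by one fixed flag changes $\beta_N$ by the coboundary of a uniformly bounded cochain. So by Lemma \ref{congruence}(2), $\beta$ restricts to the bounded volume class on each hyperbolic piece of $M$. The groups of the JSJ tori are amenable. Hence $\gen{\beta,[M]}$ is the sum of the pairings of $\beta$ with the relative fundamental classes of the pieces \cite{Gr}, and Seifert fibered pieces contribute zero. Since $Y'$ and $Y$ are homologous in $W$,
$$v_3\|M\|=\gen{\beta,[M]}=\gen{\beta,[Y']}=\gen{\beta,[Y]}\leq v_3\|Y\|.\qedhere$$
\end{proof}

\section{The number of pieces}\label{Sec-number}

We begin the proof of Theorem \ref{main}. Suppose that $M_n$ is a sequence of pairwise non-homeomorphic prime summands of predecessors of $Y$. We shall reach a contradiction in Section \ref{Sec-gluing}, passing to subsequences freely.

By Lemma \ref{inherit}(3), only finitely many $M_n$ are lens spaces, Sol torus bundles, or circle bundles over the torus. Discard these, and $S^1\times S^2$. Each remaining manifold is a union of \emph{blocks} along tori. A block is a hyperbolic piece, or else a \emph{Seifert block}, which is obtained from the product of a pair of pants with $S^1$ by filling some of its three \emph{ends} with exceptional fibers. A block may be closed. To find the blocks, cut the Seifert fibered pieces along vertical tori. We fiber prism manifolds over $S^2$. The twisted $I$-bundle $\mathcal K$ over the Klein bottle, which lies over each M\"obius band in a base, is the block with two exceptional fibers of multiplicity $2$.

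By Proposition \ref{volume} and the J{\o}rgensen--Thurston theorem \cite{Th}, we may assume that the number of hyperbolic blocks is constant. We may also assume that each is either independent of $n$, or a filling $N(s_{1,n},\dots,s_{c,n})$ of a fixed $N$ along slopes which all tend to infinity.

In the second case, choose long slopes $r_i$ with $b_{i,n}=\Delta(r_i,s_{i,n})\to\infty$, and apply Theorem \ref{bend}. For large $n$ there are parameters $\theta^n$ with $b_{i,n}\theta^n_{ij}\in\ZZ$, converging to an interior point of the parameter set. Then $\rho_{\theta^n}$ kills every $s_{i,n}$. In the first case, use the regular representation of a finite quotient given by (F1) and (F2). So for each sufficiently divisible $m$ and all large $n$, the hyperbolic blocks have nonabelian $m$-regular representations of a fixed dimension.

\begin{lemma}\label{seifert}
For each $m\geq7$ there is $d$ such that every Seifert block with nonempty boundary has a nonabelian $m$-regular representation of dimension $d$.
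\end{lemma}

\begin{proof}
The group is generated by a central element $h$ and by $x_1,x_2,x_3$. The relations are $x_1x_2x_3=1$, and $x_j^{q_j}=h^{p_j}$ for each filled end. Take the first end to be unfilled.

A single block has such a representation in some dimension. Indeed, kill $h^m$, and kill $x_j^m$ at the unfilled ends. The result is finite for $\mathcal K$. Otherwise it is an extension of a hyperbolic triangle group by $\ZZ/m$, which is residually finite. So it suffices to treat all but finitely many blocks in a common dimension.

Let $D\in\SU(2m)$ have each $m$-th root of unity as a double eigenvalue. For each $m$-th root of unity $\zeta$, we seek an irreducible representation in $\SU(2m)$ with $h=\zeta$, and with $x_j$ conjugate to $D$ at the unfilled ends. The sum over $\zeta$ is then $m$-regular.

Let $y\in\SU(2m)$ be $D$, or have at most three eigenvalues, each of multiplicity at most $m+1$. For $1\leq k\leq m$, the $k$-dimensional invariant subspaces of $D$ form a variety of dimension at most $k$. For the second kind of $y$, the dimension is at most $k(m+1)-k^2/3$. In both cases the sum of the dimensions for $D$ and $y$ is less than $k(2m-k)$. By Kleiman's transversality theorem, generic conjugates of $D$ and $y$ form an irreducible pair. At such a pair, the product map from the two conjugacy classes to $\SU(2m)$ is a submersion. So its image contains an open set, which can be kept fixed as $y$ is perturbed. Since $\zeta^{2m}=1$, the solutions of $x^q=\zeta^p$ in $\SU(2m)$ become dense as $q\to\infty$.

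Taking $y$ equal or near to $D$ settles the blocks all of whose multiplicities are large. There remains the case of two filled ends, with $q_2$ bounded and $q_3$ large. Choose $y$ with $y^{q_2}=\zeta^{p_2}$, having one eigenvalue $m$ times, another $m-1$ times, and a last eigenvalue which makes the determinant $1$. Finitely many such $y$ are needed, and the same argument applies.
\end{proof}

Taking multiples, we may assume that the representations of all blocks have one dimension $d$.

\begin{lemma}\label{number}
The number of blocks of $M_n$ is bounded.
\end{lemma}

\begin{proof}
Choose a rooted maximal tree in the graph of blocks. Fix the representation of the root, and attach conjugates of the other representations one at a time. The choices at a block $v$ form a homogeneous space $Z/Z_v$. Here $Z$ is the centralizer of the attaching torus, and $Z_v$ is that of the block. The group $Z$ is connected and its own centralizer is abelian. Since the block has nonabelian image, $\dim Z/Z_v\geq1$. Every choice extends over the remaining tori. So the number of blocks is at most $1+\dim\Hom(\pi_1M_n,\UU(d))$, which is bounded by Lemma \ref{inherit}(2).
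\end{proof}

\section{Homeomorphism types of pieces}\label{Sec-types}

In this section and the next, we apply Lemma \ref{manyCS} with $d,e,\eta$ independent of $n$ and with $\Delta(r,r')\to\infty$. This contradicts Lemma \ref{inherit}(1). We specify a family of representations only on the relevant blocks. After taking a fixed multiple, it extends over the others by their $m$-regular representations.

\begin{lemma}\label{hyperbolic}
The hyperbolic blocks are independent of $n$.
\end{lemma}

\begin{proof}
Otherwise one of them is $N(s_{1,n},\dots,s_{c,n})$ with $c\geq1$. Obtain $\sigma_t$ from $\rho_{\theta^n}$ by adding $t$ to $\theta^n_{11}$ and subtracting it from $\theta^n_{12}$. This is possible for $|t|\leq\eta$, with $\eta$ independent of $n$. The representations $\sigma_t$ kill $s_{i,n}$ for $i>1$. On $T_1$, the sum $\sigma_t\oplus\sigma_{-t}$ has the form $(A\otimes\Pi_{r_1,t})\oplus B$, where $A$ and $B$ kill $s=s_{1,n}$. Give the first filling solid torus the representation $(A\otimes\Pi_{s,t'})\oplus B$. Since $\Delta(r_1,s)\to\infty$, we have a contradiction.
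\end{proof}

Consider now a Seifert block whose first end is unfilled. Send $h$ to $-1\in\SU(2)$. For $j=2,3$, choose $\phi_j\in[\pi/4,3\pi/4]$ with $e^{iq_j\phi_j}=(-1)^{p_j}$ if the end is filled, and $\phi_j=\pi/2$ otherwise. Send $x_j$ to an element with eigenvalues $e^{\pm i\phi_j}$, and vary the angle between the axes of $x_2$ and $x_3$. We obtain a smooth family of representations $\psi_\phi$ in which $x_1$ has eigenvalues $e^{\pm i\phi}$. By the spherical triangle inequalities, $\phi$ ranges over an open interval of length at least $\pi/2$. On the other unfilled ends, $\psi_\phi$ factors through $(\ZZ/4)^2$.

\begin{lemma}\label{multiplicity}
The multiplicities of the exceptional fibers are bounded.
\end{lemma}

\begin{proof}
Suppose that the first end of a Seifert block is filled with multiplicity $q_1\to\infty$. Remove that solid torus. Choose $\phi$ near the middle of the interval, with $e^{iq_1\phi}=(-1)^{p_1}$. Let $R$ be the $m$-regular representation of the original block, where $4$ divides $m$. If the block is closed, let $R=1$. Then
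$$R\otimes(\psi_{\phi+2\pi t}\oplus\psi_{\phi-2\pi t})$$
is $m$-regular on the original boundary. On the new boundary torus it has the form $(A\otimes\Pi_{h,t})\oplus B$, where $A$ and $B$ kill the filling slope $s$. Since $\Delta(h,s)=q_1$, we conclude as in Lemma \ref{hyperbolic}.
\end{proof}

A Seifert fibered piece with boundary is determined by its base and its Seifert invariants modulo $1$. So we may assume one of two things. Either the $M_n$ are glued from fixed JSJ pieces along a fixed graph, or they are closed Seifert fibered spaces which differ only in their Euler numbers.

\section{Choices of gluing maps}\label{Sec-gluing}

\begin{definition}
A slope $r$ on a boundary torus $T$ of a piece $P$ is \emph{flexible} if, for every sufficiently divisible $m$, there is a smooth family of unitary representations of $\pi_1P$, for small $|t|$, with the following boundary values. It is $m$-regular on $\partial P-T$. On $T$ it is $(A\otimes\Pi_{r,t})\oplus B$, where $A\neq0$ and $B$ are $m$-regular.
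\end{definition}

By taking multiples, we can give finitely many such families the same $A$. We can then equalize the dimensions on all pieces by adding $m$-regular representations. If one piece has to carry several families, we take their direct sum.

\begin{lemma}\label{flexible}
Every sufficiently long slope on a hyperbolic piece is flexible. The fiber slope of any Seifert fibration of a piece is flexible.
\end{lemma}

\begin{proof}
It suffices to find a family whose boundary characters all have finite order at $t=0$, in which two characters on $T$ are multiplied by $\chi_{r,t}$ and $\chi_{r,-t}$, and the others stay constant. We then tensor it with an $m$-regular representation.

For a hyperbolic piece, apply Theorem \ref{bend} with $c=1$, starting at a rational parameter. For a Seifert fibered piece, use $\psi_{\phi+2\pi t}$, with $\phi\in\pi\QQ$, on the block containing $T$. After tensoring, extend it over the other blocks. This leaves only the fibration of $\mathcal K$ over the M\"obius band. There, send the fiber to $1$ and the core of the band to $\mathrm{diag}(e^{\pi it},e^{-\pi it})$.
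\end{proof}

Fix two flexible slopes on each boundary torus of a hyperbolic piece, the two fiber slopes on each piece $\mathcal K$, and the fiber slope on the boundary of every other Seifert fibered piece. Let $r,r'$ be chosen slopes on the two sides of a JSJ torus of $M_n$. Lemma \ref{manyCS} shows that $\Delta(r,r')$ is bounded.

These bounds leave finitely many possibilities for each gluing map, up to Dehn twists along the fiber on those sides where only one slope was chosen. Such a twist amounts to a surgery on a regular fiber, and the surgeries within one piece can be combined. So we may assume that all $M_n$ are obtained from one fixed manifold by surgery on one regular fiber in each Seifert fibered piece. The slope is $\mu+k_nh$, where $\mu$ is the meridian, $h$ is the fiber, and the integer $k_n$ depends on the piece. This description includes the closed Seifert fibered case.

\begin{lemma}\label{euler}
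The integers $k_n$ are bounded.
\end{lemma}

\begin{proof}
Suppose $|k_n|\to\infty$ for a piece $P$. Let $P^\circ$ be the complement of the surgery solid torus, with new boundary torus $T_0$. On each other boundary torus $T_j$, the adjacent piece has a flexible slope $r_j\neq h$, which is independent of $n$.

Take a standard presentation of $\pi_1P^\circ$. Its generators are $h$, surface generators, and elements $x_j$ for the boundary tori and the exceptional fibers. Define a representation $\omega_t$ in $\mathrm O(2)$ as follows. Send $h$ to the rotation by $2\pi t$, and $x_j$ to the rotation by $2\pi c_jt$. For $j\neq0$, the rational number $c_j$ is determined by $x_j^{q_j}=h^{p_j}$ or by $\omega_t(r_j)=1$. Put $c_0=-\sum_{j\neq0}c_j$. Send the surface generators to $1$ if the base is orientable, and to a fixed reflection otherwise. All relations hold.

On each $T_j$, the representation $\omega_t$ is $\Pi_{r_j,\lambda_jt}$ for some $\lambda_j\neq0$. This includes $j=0$, for a slope $r_0\neq h$ independent of $n$. Tensor $\omega_t$ with an $m$-regular representation of the surgered piece, or with the trivial one if $P$ is closed. For $j\neq0$, match the result along $T_j$ with the flexible family of the adjacent piece, taken at the parameter $\lambda_jt$. The adjacent piece may be $P$ itself. Its flexible family then only adds a constant summand on $T_0$, because the conjugacy class of $h$ is constant in that family.

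The surgeries do not change the homeomorphism types of pieces with boundary, so all dimensions and parameter ranges are independent of $n$. On $T_0$ we obtain $(A\otimes\Pi_{r_0,\lambda_0t})\oplus B$, where $A$ and $B$ kill $\mu+k_nh$. Since $\Delta(r_0,\mu+k_nh)\to\infty$, we conclude as in Lemma \ref{hyperbolic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{euler} contradicts the assumption that the $M_n$ are distinct. So only finitely many prime manifolds occur as summands of predecessors of $Y$. Each of them has a nontrivial residually finite fundamental group. Hence for some $d$, each has a noncentral representation in $\UU(d)$. These can be conjugated independently. So the number of prime summands of $Y'\leq Y$ is at most $\dim\Hom(\pi_1Y',\UU(d))$, which is bounded by Lemma \ref{inherit}(2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{knots}]
For a knot $J$, let $Y_J$ be the splice of the exterior of $J$ with that of the figure-eight knot. The exterior of a ribbon concordance from $J$ to $K$ is a homology cobordism built with $1$-handles and $2$-handles \cite{Go}. Gluing on a product shows that $Y_J\leq Y_K$. So there are finitely many possibilities for $Y_J$. If $J$ is nontrivial, its exterior is one side of a JSJ torus of $Y_J$. Hence there are finitely many exteriors, and finitely many knots by \cite{GL}.
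\end{proof}

\section{Conclusion}

The volume bound is explicit, but the rest of the proof uses compactness. Agol and Liu asked for an effective form of their theorem, and the same question arises here. For fibered knots and strongly homotopy-ribbon concordance, an algorithm is given in \cite{AR}.

\begin{question}
Is there an algorithm which, given $Y$, produces a finite list containing all its predecessors?
\end{question}

The dimension in Theorem \ref{bend} comes from separability arguments, and we have no control over it.

\begin{question}
Does every infinite family of distinct closed hyperbolic $3$-manifolds of bounded volume have infinitely many $\SU(2)$ Chern--Simons invariants?
\end{question}

\begin{thebibliography}{DLVW}
\bibitem[Ag1]{Ag1} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).
\bibitem[Ag2]{Ag2} I. Agol, \emph{Ribbon concordance of knots is a partial ordering}, Comm. Amer. Math. Soc. 2 (2022).
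\bibitem[AGM]{AGM} I. Agol, D. Groves, J. F. Manning, \emph{Residual finiteness, QCERF and fillings of hyperbolic groups}, Geom. Topol. 13 (2009).
\bibitem[AL]{AL} I. Agol, Y. Liu, \emph{Presentation length and Simon's conjecture}, J. Amer. Math. Soc. 25 (2012).
\bibitem[AR]{AR} I. Agol, Q. Ren, \emph{Ribbon concordance of fibered knots and compressions of surface homeomorphisms}, arXiv:2603.10884.
\bibitem[BB]{BB} N. Bagherifard, N. Bagherifard, \emph{Minimality and finiteness under ribbon homology cobordism}, arXiv:2612.51050.
\bibitem[BHS]{BHS} J. A. Baldwin, J. Hanselman, S. Sivek, \emph{Ribbon concordance and fibered predecessors, II: the general case}, arXiv:2602.21109.
\bibitem[BS]{BS} J. A. Baldwin, S. Sivek, \emph{Ribbon concordance and fibered predecessors}, preprint, 2025.
\bibitem[BBI]{BBI} M. Bucher, M. Burger, A. Iozzi, \emph{The bounded Borel class and $3$-manifold groups}, Duke Math. J. 167 (2018).
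\bibitem[ChS]{ChS} J. Cheeger, J. Simons, \emph{Differential characters and geometric invariants}, in Lecture Notes in Math. 1167, Springer, 1985.
\bibitem[CF]{CF} D. Cooper, D. Futer, \emph{Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic $3$-manifolds}, Geom. Topol. 23 (2019).
\bibitem[DLVW]{DLVW} A. Daemi, T. Lidman, D. S. Vela-Vick, C.-M. M. Wong, \emph{Ribbon homology cobordisms}, Adv. Math. 408 (2022).
\bibitem[Ei]{Ei} E. Einstein, \emph{Hierarchies for relatively hyperbolic virtually special groups}, arXiv:1903.12284.
\bibitem[ES]{ES} G. Elek, E. Szab\'o, \emph{Hyperlinearity, essentially free actions and $L^2$-invariants. The sofic property}, Math. Ann. 332 (2005).
\bibitem[FMZ]{FMZ} S. Friedl, F. Misev, R. Zentner, \emph{Rational homology ribbon cobordism is a partial order}, preprint, 2022.
\bibitem[GR]{GR} M. Gerstenhaber, O. S. Rothaus, \emph{The solution of sets of equations in groups}, Proc. Nat. Acad. Sci. U.S.A. 48 (1962).
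\bibitem[Gi]{Gi} R. Gitik, \emph{Ping-pong on negatively curved groups}, J. Algebra 217 (1999).
\bibitem[Go]{Go} C. McA. Gordon, \emph{Ribbon concordance of knots in the $3$-sphere}, Math. Ann. 257 (1981).
\bibitem[GL]{GL} C. McA. Gordon, J. Luecke, \emph{Knots are determined by their complements}, J. Amer. Math. Soc. 2 (1989).
\bibitem[Gr]{Gr} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).
\bibitem[GM]{GM} D. Groves, J. F. Manning, \emph{Quasiconvexity and Dehn filling}, Amer. J. Math. 143 (2021).
\bibitem[Hu]{Hu} M. Huber, \emph{Ribbon cobordisms as a partial order}, preprint, 2022.
\bibitem[JM]{JM} D. Johnson, J. J. Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Progr. Math. 67, Birkh\"auser, 1987.
\bibitem[KK]{KK} P. Kirk, E. Klassen, \emph{Chern--Simons invariants of $3$-manifolds decomposed along tori and the circle bundle over the representation space of $T^2$}, Comm. Math. Phys. 153 (1993).
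\bibitem[Li]{Li} Y. Liu, \emph{Finiteness of nonzero degree maps between three-manifolds}, J. Topol. 13 (2020).
\bibitem[Lu]{Lu} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.
\bibitem[MM]{MM} A. Minasyan, L. Mineh, \emph{Quasiconvexity of virtual joins and separability of products in relatively hyperbolic groups}, arXiv:2207.03362.
\bibitem[Os]{Os} D. Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007).
\bibitem[Th]{Th} W. P. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1980.
\bibitem[Wi]{Wi} D. T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton, 2021.
\end{thebibliography}

\end{document}
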